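\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introtheorem}{Theorem}
\newtheorem{introconjecture}[introtheorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem*{remark*}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\bq}{\mathbf q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\fn}{\mathfrak n}
\newcommand{\tH}{\widetilde H}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
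\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cor}{cor}

\title{Counting local systems with reductive structure group on curves over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $U$ be a smooth curve defined over a finite field and let $G$ be a reductive group over $\Ql$. We consider the irreducible $G$-local systems on $U$ with prescribed local monodromy. We prove that the number of those fixed by the $k$-th power of Frobenius has the form $\sum m_i\alpha_i^k$, where the $m_i$ are integers and the $\alpha_i$ are Weil numbers. Thus the Lefschetz-type formula predicted by Deligne for $\GL_n$ holds for every reductive group, in every characteristic. The same is true for local systems with Zariski dense monodromy. The proof uses automorphic forms only on general linear groups.
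\end{abstract}

\tableofcontents

\section{Introduction}

Let $\bF$ be an algebraic closure of a finite field $\bF_q$ of characteristic $p$, and fix a prime $\ell\neq p$. Let $U$ be a smooth connected curve over $\bF$ which is defined over $\bF_q$. Write $\pi$ for its \'etale fundamental group and $I_s$ for the inertia group at a puncture $s$.

Let $G$ be a reductive group over $\Ql$, not necessarily connected, with Lie algebra $\mathfrak g$. A \emph{$G$-local system} is a conjugacy class of continuous homomorphisms $\sigma:\pi\to G$. Its \emph{monodromy group} is the Zariski closure of $\sigma(\pi)$. We call $\sigma$ \emph{semisimple} if this group is reductive, and \emph{irreducible} if moreover $\mathfrak g^{\sigma(\pi)}=\mathfrak g^G$. For connected $G$, irreducibility means that $\sigma(\pi)$ lies in no proper parabolic subgroup.

Fix continuous homomorphisms $R_s:I_s\to G$. We say that $\sigma$ has \emph{type $R$} if $\sigma(\gamma)$ is conjugate to $R_s(\gamma)$ for all $s$ and all $\gamma\in I_s$. Tame inertia is procyclic, so for tame $R_s$ this just says that $\sigma|_{I_s}$ is conjugate to $R_s$. We always assume that the Frobenius $F$ preserves the collection $R$ up to conjugacy. Then $F$ permutes the local systems of type $R$.

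A \emph{$q$-Weil number} is an algebraic number all of whose conjugates have absolute value $q^{i/2}$, for a single $i\in\Z$. A set $E$ with a permutation $F$ is \emph{of Lefschetz type} if there are finitely many integers $m_i$ and $q$-Weil numbers $\alpha_i$, the latter being algebraic integers, such that
\[
|E^{F^k}|=\sum_i m_i\alpha_i^k\qquad\text{for all }k\geq1.
\]
The zeta function $\exp\sum_k|E^{F^k}|x^k/k$ is then rational. The counting problem for local systems is the following.

\begin{introconjecture}\label{conj:intro}
The set of irreducible $G$-local systems of type $R$ is of Lefschetz type.
\end{introconjecture}

For $G=\GL_n$ and tame $R$, this was conjectured by Deligne \cite[2.15(i)]{De2}, following a computation of Drinfeld \cite{Dr1}; see also \cite{Ko}. Cases of it were proved by Arinkin (see \cite[\S3]{De2}) and in \cite{DF,Fl,Yu1,Yu2,Yu3}. For other groups, the closest works are \cite{Gr,Yu4}, which count automorphic representations with special local components rather than local systems. Our subject is the case of an arbitrary group.

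\begin{introtheorem}\label{thm:intro}
Conjecture \ref{conj:intro} holds for every reductive group $G$. It remains true if irreducible local systems are replaced by semisimple ones, or by those whose monodromy group is $G$.
\end{introtheorem}

\begin{remark*}
Theorem \ref{thm:main} allows finer conditions on the monodromy group. We do not compute the $m_i$ and $\alpha_i$, so the predictions of \cite{De2} about their values are not addressed here. For wild $R_s$ and general $G$, the type is a coarser invariant than the conjugacy class of $\sigma|_{I_s}$, and we make no claim about the finer count.
\end{remark*}

\subsection{Motivation}
The formula in Conjecture \ref{conj:intro} is what one would expect from a fixed point formula for $F$ on a moduli space of local systems. Over the complex numbers such a space exists for every $G$, and this suggests that $\GL_n$ should not be special.

The cases listed above rely on the Langlands correspondence for $\GL_n$. For other groups, the parametrization of \cite{VLaf} is not a bijection, and to count parameters with it one has to know its image and its multiplicities.

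Nor does a formula for $\GL_n$ imply one for $G$ by means of a faithful representation. A subset of a set of Lefschetz type need not be of Lefschetz type. Infinitely many monodromy groups can occur, already for $\SL_2$. Finally, two different $G$-local systems can become isomorphic in every representation of $G$ (see \cite{Bl,La}), so linear local systems do not even tell us directly which $G$-local systems are fixed by $F^k$.

\subsection{Idea of the proof}
The guiding idea is due to Aizenbud and Avni \cite{AA}. They write a multiplicity as a trace of Frobenius divided by the order of a finite reductive group, estimate it over large extensions of $\bF_q$ using weights, and return to $\bF_q$ using the fact that it is an integer. We do the same with the number of local systems. This number is unbounded, so their periodicity lemma is replaced by Lemma \ref{lem:rigid}: a Lefschetz formula that holds up to $o(1)$ as $k\to\infty$ yields an exact one for all $k$.

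Since an error is allowed, we need only approximate the projection onto the cusp forms that we want to count. Over a large field, weights separate the spectrum so well that a polynomial in Hecke operators, independent of $k$, does this (Lemma \ref{lem:detect}). In this way we can impose conditions on the invariants in tensor products of several local systems, and divide by finite equivalence relations of the same kind (Theorem \ref{thm:GL}). Hecke operators were used to isolate parts of the spectrum over a fixed global field in \cite{LV,BLZZ,CX}.

We then present the set of $G$-local systems as such a quotient. After lifting through an isogeny, a $G$-local system splits into a part with dense image in a simply connected group and a part with finite image. The first is recognized from its tensor invariants, in the spirit of \cite{LP}, by a theorem of Kazhdan, Larsen and Varshavsky \cite{KLV}. The second is described by Jordan's theorem and characters of Jacobians. Lifting to simply connected groups, and reconstruction from local systems on finite covers, are also central in \cite{Dr2}.

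\subsection{Structure of the paper}
\S\ref{sec:GL} treats linear local systems. Its result is stated in \S\S\ref{ssec:GL.form}, and the automorphic input is summarized in \S\S\ref{ssec:aut}. We compute traces of Hecke operators in \S\S\ref{ssec:trace}, construct approximate projections in \S\S\ref{ssec:proj}, and conclude in \S\S\ref{ssec:GL.pf}.

\S\ref{sec:red} treats general $G$. The two parts of a $G$-local system are studied in \S\S\ref{ssec:ss} and \S\S\ref{ssec:torus}, and are put together in \S\S\ref{ssec:main.pf}.

Appendix \ref{app:aut} derives the automorphic input from the literature.

\section{The $\GL$ case}\label{sec:GL}

\subsection{Formulation of the result for linear local systems}\label{ssec:GL.form}
We identify $\Ql$ with $\C$, and weights refer to this identification. In this section varieties are quasi-projective over $\bF$. Curves are smooth and may be disconnected. A local system is \emph{periodic} if some positive power of Frobenius fixes its class. Its local monodromy is then quasi-unipotent.

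\begin{notation}
For a curve $C$, let $\cE(C)$ be the set of classes of periodic $\Ql$-local systems on $C$ that are irreducible or zero on each component. A \emph{block} is the set of all elements of $\cE(C)$ with given ranks and with given isomorphism classes of local monodromy.
\end{notation}

\begin{definition}\label{def:definable}\leavevmode
\begin{enumerate}
\item A \emph{term} $\cT$ on a variety $D$ consists of a finite \'etale morphism $\widetilde D=\widetilde D^+\sqcup\widetilde D^-\to D$, a morphism $\varphi:\widetilde D\to C$, and a local system $\tau$ on $D$ with finite monodromy. It sends a local system $\sigma$ on $C$ to the local system on $D$ with stalks
\[
\cT(\sigma)_x=\tau_x\otimes\bigotimes_{y\in\widetilde D^+_x}\sigma_{\varphi(y)}\otimes\bigotimes_{y\in\widetilde D^-_x}\sigma^\vee_{\varphi(y)}.
\]
\item A \emph{test} is a function $t(\sigma)=\dim H^0(D,\cT(\sigma))$, where $D$ is a connected curve.
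\item An \emph{atom} is a subset of a block given by prescribing the values of finitely many tests. A \emph{definable set} is a finite union of atoms.
\end{enumerate}
\end{definition}

A test is bounded on each block, so definable sets are closed under intersections and differences. They are also closed under products, where $\cE(C)\times\cE(C')=\cE(C\sqcup C')$.

\begin{theorem}\label{thm:GL}
Let $C$ be defined over $\bF_q$ and let $P\subset\cE(C)$ be an $F$-stable definable set. Let $\sim$ be an $F$-stable definable equivalence relation on $P$ whose classes have bounded size. Then $P/\!\sim$ is of Lefschetz type.
\end{theorem}

To get integer coefficients after taking the quotient, we work equivariantly. Let a finite group $\Gamma$ act on $C$ over $\bF_q$, and let $W\subset\Gamma\times\langle F\rangle$ be a subgroup of finite index. For $w=\gamma F^k$ put $\bq=\bq(w)=q^k$, and let $W^+\subset W$ be the set of elements with $k>0$.

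A \emph{$W$-variety} is a variety $Y$ with a semilinear action of $W$ in which every $w\in W^+$ is the Frobenius of a model $Y_w$ over $\bF_{\bq}$. A finite-dimensional representation of $W$ is \emph{mixed} if the eigenvalues of every $w\in W^+$ are $\bq(w)$-Weil numbers.

\begin{proposition}\label{prop:asym}
Let $A\subset\cE(C)$ be definable and $W$-stable. Then $A^w$ is finite for every $w\in W^+$, and there is a virtual mixed representation $M$ of $W$ such that
\[
|A^w|-\tr(w\mid M)\to0\qquad\text{as }\bq(w)\to\infty.
\]
\end{proposition}

Every test is defined over a finite field, so it has finitely many $W$-translates. Hence $A$ has a finite partition into atoms that are permuted by $W$. Inducing representations from the stabilizers of these atoms, we see that it is enough to prove the proposition for a nonempty $W$-stable atom. We fix such an atom $A$ until the proposition is proved. We discard the components of $C$ on which its rank is zero; if none remain, $A$ is a point and there is nothing to prove.

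\subsection{Automorphic forms}\label{ssec:aut}
Let $n$ be the rank of the elements of $A$, a locally constant function on $C$. Let $\fn$ be their Artin conductor, a divisor on the smooth compactification $\overline C$.

\begin{notation}\label{not:aut}
Let $w\in W^+$.
\begin{itemize}
\item $\Bun$ is the stack of vector bundles $\mathcal V$ of rank $n$ on $\overline C$ with a surjection $\mathcal V\to\mathcal O_{\fn}$. The set of isomorphism classes of such pairs on $\overline C_w$ is $\Bun_w$. We give a point of it the measure $1/|\Aut|$.
\item $\mathscr H_w$ is the tensor product of the spherical Hecke algebras at the closed points of $C_w$. It acts on $L^2(\Bun_w)$.
\item $\Sigma_w$ is the set of semisimple Weil local systems of rank $n$ on $C_w$ with the following properties. The irreducible constituents are pure, with integer weights of absolute value at most $\max n$. The slopes at the punctures are at most $\deg\fn$. The multiset of Frobenius eigenvalues at each closed point is stable under $z\mapsto1/\bar z$.
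\item For $h\in\mathscr H_w$, the function $\widehat h$ on $\Sigma_w$ is the Satake transform of $h$.
\item $\Sigma=\bigsqcup_{w\in W^+}\Sigma_w$. The subset $\widetilde A\subset\Sigma$ consists of the $\sigma$ that are pure of weight $0$ and whose underlying local system on $C$ lies in $A$.
\end{itemize}
\end{notation}

Let $\cU\subset\Bun$ be a $W$-stable open substack of finite type and let $h$ be an operator on $L^2(\Bun_w)$. We write $\Tr_\cU(h)$ for the sum of the diagonal entries of $h$ over the finite set $\cU_w$. Note that $|\Tr_\cU(h)|\leq|\cU_w|\cdot\|h\|$.

\begin{theorem}\label{thm:aut}
There is a $W$-stable open substack $\cU\subset\Bun$ of finite type, consisting of bundles of degree $0$ on each component, with the following property. For every $w\in W^+$ there is an orthogonal projection $\Pi_w$ on $L^2(\Bun_w)$ such that $|A^w|=\Tr_\cU(\Pi_w)$ and
\[
\|h-\Pi_w\|\leq\sup_{\Sigma_w}|\widehat h-1_{\widetilde A}|\qquad\text{for all }h\in\mathscr H_w.
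\]
\end{theorem}

Appendix \ref{app:aut} deduces this from \cite{Laf,JPSS,MW1,MW2}.

\subsection{Traces of Hecke operators}\label{ssec:trace}
Call a term \emph{equivariant} if all of its data are $W$-equivariant and $\tau$ has finite monodromy on the models $D_w$. Any term $\cT$ on $D$ is equivariant for $\langle F^e\rangle$, for some $e>0$ with $F^e\in W$. It then defines an equivariant term on $W\times^{\langle F^e\rangle}D$, which we call the \emph{induced term}. The cohomology of the induced term at $\sigma$ is
\[
\bigoplus_{g\in W/\langle F^e\rangle}H^*_c(D,\cT(g\sigma)).
\]

\begin{notation}
For an equivariant term $\cT$ on $D$ and $\sigma\in\Sigma_w$, put
\[
L_\cT(\sigma,x)=\prod_i\det\big(1-xw\mid H^i_c(D,\cT(\sigma))\big)^{(-1)^{i+1}}.
\]
Let $\cR$ be the ring of functions on $\Sigma$ generated over $\Z$ by $\bq^{\pm1/2}$ and the coefficients of all these power series.
\end{notation}

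By the Euler product, the coefficient of $x^j$ in $L_\cT$ is
\begin{equation}\label{eq:coef}
\sum_b\tr\Big(w\ \Big|\ \bigotimes_y\Sym^{m_y}\cT(\sigma)_y\Big),
\end{equation}
where $b=\sum m_yy$ runs over the $w$-stable effective zero-cycles of degree $j$ on $D$. It follows that every element of $\cR$ is $O(\bq^c)$ for some $c$. Here and below, implied constants are independent of $w$ and $\sigma$.

The ring $\cR$ contains the coefficients of $L_\cT^{-1}$. It is stable under complex conjugation: by the last condition defining $\Sigma_w$, conjugation replaces a term by its dual.

Choose a $W$-stable divisor $O$ on $\overline C$ such that $\mathcal V(O)$ is globally generated and has no $H^1$, for all $\mathcal V$ in $\cU$. The number $r=\dim H^0(\mathcal V(O))$ is constant. The points of $\cU$ together with a basis of this space form a $W$-variety $Q$, by the usual Quot scheme construction. A point of $\cU_w$ has $|\GL_r(\bF_\bq)|/|\Aut|$ preimages in $Q^w$. In particular, $|\cU_w|=O(\bq^{\dim Q})$.

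\begin{lemma}\label{lem:trace}
For every $f\in\cR$ there are elements $h_w\in\mathscr H_w$ and a virtual mixed representation $M$ of $W$ such that, for all $w\in W^+$,
\[
\widehat h_w=f|_{\Sigma_w},\qquad\Tr_\cU(h_w)=\frac{\tr(w\mid M)}{|\GL_r(\bF_\bq)|}.
\]
\end{lemma}

\begin{proof}
The function $\bq^{1/2}$ is a mixed character of $W$. So we may assume that $f$ is a product of functions of the form \eqref{eq:coef}. We first rewrite one such factor.

Let $Z_b\subset C$ be the image under $\varphi$ of the part of $\widetilde D$ above the support of $b$. The vector space in \eqref{eq:coef} is obtained from the stalks $(\sigma_z)_{z\in Z_b}$ by applying an algebraic representation of $\prod_{z\in Z_b}\GL_{n(z)}$. It is therefore canonically
\[
\bigoplus_\mu M_{b,\mu}\otimes\bigotimes_{z\in Z_b}V_{\mu(z)}(\sigma_z).
\]
Here $\mu$ assigns a dominant weight to each point of $Z_b$, and the multiplicity space $M_{b,\mu}$ does not depend on $\sigma$.

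Let $z$ be a closed point of $C_w$ with $q_z$ elements in its residue field, and let $h_{z,\nu}$ be the characteristic function of the double coset of type $\nu$. The character of $V_\mu$ is the Satake transform of $\sum_\nu P_{\mu\nu}(q_z^{1/2})h_{z,\nu}$, where the $P_{\mu\nu}$ are universal Laurent polynomials with non-negative integer coefficients \cite[III.6, V.3]{Mac}. Let $K_{\mu\nu}$ be the sum of characters of $W$ whose trace is $P_{\mu\nu}(\bq^{1/2})$, and put
\[
\mathcal K_{b,\mu,\nu}=M_{b,\mu}\otimes\bigotimes_{z\in Z_b}K_{\mu(z)\nu(z)}.
\]
If $w$ permutes $d$ tensor factors cyclically, its trace on their product is the trace of $w^d$ on one of them. Hence \eqref{eq:coef} is the Satake transform of
\begin{equation}\label{eq:hecke}
\sum_{(b,\mu,\nu)\in B^w}\tr(w\mid\mathcal K_{b,\mu,\nu})\prod_{z\in Z_b/\langle w\rangle}h_{z,\nu(z)},
\end{equation}
where $B$ is the set of triples with $\mathcal K_{b,\mu,\nu}\neq0$.

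To make $B$ a $W$-variety, divide the zero-cycles according to their multiplicities and to the coincidences among the points $\varphi(y)$. The pieces are reduced locally closed subvarieties of configuration spaces of $D$. Over each piece, the sets $Z_b$ form a finite \'etale cover that maps to $C$, and the pairs $(\mu,\nu)$ form another finite \'etale cover. Then $\mathcal K$ is an equivariant local system on $B$. It is a sum of local systems with finite monodromy twisted by powers of $\bq^{1/2}$.

The product of Hecke operators in \eqref{eq:hecke} sums a function over the $w$-fixed modifications of a bundle that have relative position $\nu(z)$ at each $z\in Z_b$.

Now let $f$ have $m$ factors, with data $(B_i,\mathcal K_i)$, and let $h_w$ be the product of the corresponding operators \eqref{eq:hecke}. Let $\Xi$ be the $W$-variety that classifies
\begin{itemize}
\item a point of $Q$, with underlying bundle $\mathc{V}_0$, and a point of each $B_i$;
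\item a chain of modifications $\mathcal V_0\dashrightarrow\cdots\dashrightarrow\mathcal V_m$ of the types given by these points;
\item an isomorphism $\mathcal V_m\cong\mathcal V_0$ compatible with the maps to $\mathcal O_\fn$.
\end{itemize}
When such an isomorphism exists, the number of them is $|\Aut|$. Therefore
\[
|\GL_r(\bF_\bq)|\cdot\Tr_\cU(h_w)=\sum_{\xi\in\Xi^w}\tr\big(w\mid(\mathcal K_1\otimes\cdots\otimes\mathcal K_m)_\xi\big).
\]
By Grothendieck's trace formula we can take $M=\sum_i(-1)^iH^i_c(\Xi,\mathcal K_1\otimes\cdots\otimes\mathcal K_m)$. It is mixed by \cite[3.3.1]{De1}.
\end{proof}

\subsection{Approximate projections}\label{ssec:proj}

\begin{definition}
A subset $B\subset\Sigma$ is \emph{detectable} if for every $c$ there is $f\in\cR$ with $f=1_B+O(\bq^{-c})$.
\end{definition}

Detectable sets form a Boolean algebra. To detect a set, a first approximation is enough:

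\begin{lemma}\label{lem:iterate}
Let $B$ be detectable and let $B'\subset B$. If some $f\in\cR$ satisfies $f=1_{B'}+O(\bq^{-1/2})$ on $B$, then $B'$ is detectable.
\end{lemma}

\begin{proof}
After multiplying $f$ by a sufficiently good approximation of $1_B$, the estimate holds on all of $\Sigma$. Replacing $f$ by $3f^2-2f^3$ improves an error $O(\bq^{-c})$ to $O(\bq^{-2c})$, and this can be repeated.
\end{proof}

We denote the elementary symmetric functions by $e_j$.

\begin{lemma}\label{lem:weights}
Let $B$ be detectable. Suppose that a finite multiset $\alpha(\sigma)$ of complex numbers is given for every $\sigma\in B$, with $|\alpha_i|=\bq^{v_i/2}$ and $v_i\in\Z$. Assume that the multiset $v(\sigma)$ takes finitely many values, and that every $e_j(\alpha)$ is the restriction of an element of $\cR$. Then the fibers of $v$ are detectable.
\end{lemma}

\begin{proof}
Multiplying $\alpha$ by a power of $\bq$, we may assume that all $v_i$ are positive. List them in non-increasing order and continue the list by zeros. Let $u$ be a value of $v$ with the largest Euclidean norm. By induction on the number of values, it is enough to detect the fiber over $u$. Put
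\[
f=\bq^{-\langle u,u\rangle}\prod_j|e_j(\alpha)|^{2(u_j-u_{j+1})}.
\]
Since $|e_j(\alpha)|^2=O(\bq^{v_1+\dots+v_j})$, we have $f=O(\bq^{\langle u,v\rangle-\langle u,u\rangle})$. If $v\neq u$, then $\langle u,v\rangle<\langle u,u\rangle$ by the choice of $u$, so $f=O(\bq^{-1})$.

If $v=u$ and $u_j>u_{j+1}$, then a single monomial dominates $e_j(\alpha)$, and
\[
|e_j(\alpha)|^2=\bq^{u_1+\dots+u_j}\big(1+O(\bq^{-1/2})\big).
\]
So $f=1+O(\bq^{-1/2})$ on this fiber, and Lemma \ref{lem:iterate} applies.
\end{proof}

\begin{lemma}\label{lem:detect}
The set $\widetilde A$ is detectable.
\end{lemma}

\begin{proof}
Only finitely many terms will be induced, and we use the same $e$ for all of them. Sums over $g$ run over $W/\langle F^e\rangle$.

\emph{Step 1: purity.} Let $D\subset C$ be a finite $W$-stable set that meets every component, and let $\cT(\sigma)=\sigma|_D$. Then $L_\cT^{-1}=\det(1-xw\mid\bigoplus_{y\in D}\sigma_y)$. By Lemma \ref{lem:weights}, the set $B_1$ of all $\sigma$ that are pure of weight $0$ is detectable.

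\emph{Step 2: local monodromy.} Let $s$ be a puncture of $C$, and write $\sigma_s$ for the local monodromy of $\sigma$ there. A quasi-unipotent representation of $I_s$ has a unique decomposition $\rho\cong\bigoplus_b\rho^{(b)}\otimes J_b$, where $\rho^{(b)}$ has finite image and $J_b$ is the unipotent Jordan block of size $b$. We have
\[
(\rho,\rho'):=\dim\Hom_{I_s}(\rho,\rho')=\sum_{b,b'}\min(b,b')\dim\Hom_{I_s}(\rho^{(b)},\rho'^{(b')}).
\]
The matrix $(\min(b,b'))$ is positive definite. So, if $\rho$ is the local monodromy of the elements of $A$ at $s$, the number
\[
\delta_s(\sigma)=(\sigma_s,\sigma_s)-2(\rho,\sigma_s)+(\rho,\rho)
\]
is non-negative, and it vanishes exactly when $\sigma_s\cong\rho$. Up to a constant, $\delta_s$ is a linear combination of the numbers of unipotent Jordan blocks of given sizes in $\mathcal F_s\otimes\eta$. Here $(\mathcal F,\eta)$ is either $(\sigma\otimes\sigma^\vee,1)$ or $(\sigma,\rho^{(b)\vee})$.

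We now express these numbers by weights. By \cite{Ka}, a representation with finite image of the inertia group of $\mathbb G_m$ at $0$ extends to a local system with finite monodromy on $\mathbb G_m$. Pull back along a rational function that is a uniformizer at $s$. This gives a connected open $D\subset C$ and a local system $\tau$ on $D$, with finite monodromy, such that $\tau_s\cong\eta$. We may assume that $D$ has a puncture other than $s$.

By Riemann--Roch, there is a regular function on $D\cup\{s\}$ with poles of large order prime to $p$ at all the other punctures. Twist $\tau$ by its Artin--Schreier sheaf. Then all slopes of $\tau$ at those punctures exceed $\deg\fn$, so $\mathcal F\otimes\tau$ has no inertia invariants there. Consequently $H^0_c$ and $H^2_c$ of $\mathcal F\otimes\tau$ vanish, and there is an exact sequence
\[
0\to(\mathcal F_s\otimes\eta)^{I_s}\to H^1_c(D,\mathcal F\otimes\tau)\to H^1(\overline D,j_*(\mathcal F\otimes\tau))\to0.
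\]
Let $\sigma\in B_1$. The group on the right is pure of weight $1$ by \cite[3.2.3]{De1}. By \cite[1.8.4]{De1}, each unipotent Jordan block of size $b$ contributes one eigenvalue of weight $1-b$ to the group on the left. The middle group has bounded dimension, by the Grothendieck--Ogg--Shafarevich formula.

Apply Lemma \ref{lem:weights} to the eigenvalues of $w$ on $H^1_c$ of the induced terms. It shows that the fibers of $\sum_s\sum_g\delta_s(g\sigma)$ on $B_1$ are detectable. Since $A$ is $W$-stable, the zero fiber $B_2$ consists exactly of the $\sigma\in B_1$ that have the local monodromy of $A$.

\emph{Step 3: tests.} Elements of $B_2$ are geometrically semisimple \cite[3.4]{De1}. So $\widetilde A$ is cut out in $B_2$ by finitely many equations $t=a$, with $t$ a test. These are the equations of $A$, together with $\dim\End=1$ on each component of $C$.

Let $t$ come from a term $\cT$ on a curve $D$. For $d=1,2$, let $\cT_d$ be the term induced from $\cT^{\boxtimes d}$ on $D^d$. On $B_2$ its Betti numbers are bounded, by the Grothendieck--Ogg--Shafarevich and K\"unneth formulas. Its top cohomology $H^{2d}_c$ is pure of weight $2d$ and has dimension
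\[
\beta_d(\sigma)=\sum_gt(g\sigma)^d.
\]
The other cohomology groups have weights at most $2d-1$. Thus the coefficients $f_j\in\cR$ of $L_{\cT_d}(\sigma,x\bq^{-d})^{-1}$ differ by $O(\bq^{-1/2})$ from those of the polynomial $\det(1-x\bq^{-d}w\mid H_c^{2d})$, whose roots have absolute value $1$.

If $m$ is the largest value of $\beta_d$, it follows that $|f_m|^2=1_{\{\beta_d=m\}}+O(\bq^{-1/2})$ on $B_2$. By Lemma \ref{lem:iterate} and descending induction, all fibers of $\beta_d$ on $B_2$ are detectable. The function $\sum_g(t(g\sigma)-a)^2$ is determined by $\beta_1$ and $\beta_2$, so its zero set in $B_2$ is detectable. This set contains $\widetilde A$, because $A$ is $W$-stable, and $t=a$ on it. Intersecting these sets over all the equations gives $\widetilde A$.
\end{proof}

\subsection{Proof of the result for linear local systems (Theorem \ref{thm:GL})}\label{ssec:GL.pf}

\begin{proof}[Proof of Proposition \ref{prop:asym}]
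Finiteness is part of Theorem \ref{thm:aut}. By Lemma \ref{lem:detect}, there is $f\in\cR$ with $f=1_{\widetilde A}+O(\bq^{-\dim Q-1})$. Let $h_w$ and $M$ be given by Lemma \ref{lem:trace}. By Theorem \ref{thm:aut},
\[
|A^w|=\Tr_\cU(h_w)+O(\bq^{-1})=\frac{\tr(w\mid M)}{|\GL_r(\bF_\bq)|}+O(\bq^{-1}).
\]
The function $|\GL_r(\bF_\bq)|^{-1}=\bq^{-r^2}\prod_{i=1}^r(1-\bq^{-i})^{-1}$ is a power series in $\bq^{-1}$ with integer coefficients. Truncating it far enough proves the assertion.
\end{proof}

The error term is removed by the next lemma. The first half of its proof is a classical argument on integer sequences, going back to Fatou and Pisot.

\begin{lemma}\label{lem:rigid}
Let $F$ be a permutation of a set $E$ such that all the numbers $N(k)=|E^{F^k}|$ are finite. Suppose that $N(k)-\sum m_i\alpha_i^k\to0$, for finitely many integers $m_i$ and $q$-Weil numbers $\alpha_i$. Then $E$ is of Lefschetz type.
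\end{lemma}

\begin{proof}
We may assume that the $\alpha_i$ are distinct, that $m_i\neq0$, and that $|\alpha_i|\geq1$. Put $L(k)=\sum m_i\alpha_i^k$. Let $\mathsf S$ be the shift operator on sequences. Let $P\in\Z[x]$ be a polynomial whose roots are simple and are exactly the conjugates of the $\alpha_i$.

The sequence $P(\mathsf S)N=P(\mathsf S)(N-L)$ consists of integers and tends to zero, so it is eventually zero. Hence $N(k)-L(k)=\sum_{P(\beta)=0}c_\beta\beta^k$ for large $k$. Put $P_\beta=P/(x-\beta)$. Applying $P_\beta(\mathsf S)$ gives $c_\beta P'(\beta)\beta^k\to0$. As $|\beta|\geq1$, we get $c_\beta=0$. So $N(k)=L(k)$ for large $k$.

For large $k$, the number $m_iP'(\alpha_i)\alpha_i^k=(P_{\alpha_i}(\mathsf S)N)(k)$ lies in the $\Z$-span of the coefficients of $P_{\alpha_i}$. Thus $\alpha_i$ is an algebraic integer. Running the recurrence $P(\mathsf S)L=0$ backwards shows that $L(k)$ is rational, hence an integer, for every $k\geq1$.

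Now fix $k$ and let $r$ be a large prime. The orbits of $F^k$ on $E^{F^{kr}}$ have size $1$ or $r$. Therefore
\[
N(k)\equiv N(kr)=L(kr)\equiv L(k)^r\equiv L(k)\pmod r.
\]
Since $r$ can be arbitrarily large, $N(k)=L(k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:GL}]
Let $m_0$ bound the sizes of the classes. A class fixed by $F^k$ consists of fixed points of $F^{k\cdot m_0!}$. So the number $N(k)$ of such classes is finite.

Let $P_m\subset\cE(C\sqcup\dots\sqcup C)$ be the set of $m$-tuples of equivalent elements. It is definable and stable under $S_m\times\langle F\rangle$. For a class $\xi$ fixed by $F^k$, we have $\det(1-F^k\mid\C[\xi])=0$, which means that $\sum_{m\geq1}(-1)^{m-1}\tr(F^k\mid\Lambda^m\C[\xi])=1$. Summing over $\xi$ gives
\[
N(k)=\sum_{m=1}^{m_0}\frac{(-1)^{m-1}}{m!}\sum_{g\in S_m}\operatorname{sgn}(g)\,|P_m^{gF^k}|.
\]
Let $M_m$ be the virtual representation attached to $P_m$ by Proposition \ref{prop:asym}. Then
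\[
N(k)=\sum_{m=1}^{m_0}(-1)^{m-1}\tr\big(F^k\mid\Hom_{S_m}(\operatorname{sgn},M_m)\big)+o(1),
\]
and Lemma \ref{lem:rigid} applies.
\end{proof}

\section{Reduction to the $\GL$ case}\label{sec:red}

\subsection{Formulation of the result for general groups}
Write $H_\sigma$ for the identity component of the monodromy group of $\sigma$. A periodic $\sigma$ extends to a Weil group. So, if it is also semisimple, $H_\sigma$ is a semisimple group by Grothendieck's theorem \cite[1.3.8]{De1}. Recall that $G$ has finitely many conjugacy classes of connected semisimple subgroups.

\begin{notation}
Let $H\subset G$ be a connected semisimple subgroup and let $\cX$ be a $G$-variety over $\Ql$. Denote by $E(R,H,\cX)$ the set of periodic $G$-local systems $\sigma$ of type $R$ such that $H_\sigma$ is conjugate to $H$ and $\sigma(\pi)$ has no fixed point on $\cX$.
\end{notation}

\begin{theorem}\label{thm:main}
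The set $E(R,H,\cX)$ is of Lefschetz type.
\end{theorem}

This implies Theorem \ref{thm:intro}. For irreducible local systems, take $\cX=\mathfrak g\setminus\mathfrak g^G$ and sum over $H$. For semisimple ones, take $\cX=\emptyset$. For monodromy group $G$, we may assume that $G^\circ$ is semisimple. We then take $H=G^\circ$ and $\cX=\bigsqcup G/G'$, where $G^\circ\subset G'\subsetneq G$.

We may add punctures with trivial $R_s$, so we assume that $U$ is affine. We lift $F$ to an automorphism of $\pi$, and let it act on homomorphisms by $\sigma\mapsto\sigma\circ F^{-1}$.

\subsection{Finiteness lemmas}
Let $\pi_0\subset\pi$ be an open normal subgroup. A continuous homomorphism $\sigma$ from $\pi$ to a reductive group is \emph{$\pi_0$-admissible} if $H_\sigma$ is semisimple and all the groups $\sigma(I_s\cap\pi_0)$ are unipotent.

Such a homomorphism is tame on $\pi_0$. So it factors through $\overline\pi=\pi/K$, where $K$ is the kernel of the map from $\pi_0$ to its tame quotient. That tame quotient is topologically finitely generated, by a theorem of Grothendieck, and it is projective by \cite{ESS}. Hence $\overline\pi$ has finitely many open subgroups of each index. Also, for a finite $\overline\pi$-module $Z$, the set of $1$-cocycles and the group $H^2(\overline\pi,Z)$ are finite.

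We will use that a finite group has finitely many conjugacy classes of homomorphisms to a linear algebraic group in characteristic $0$.

\begin{lemma}\label{lem:jordan}
Given $G$ and $\pi_0$, there is an open normal subgroup $\pi'\subset\pi$ with the following property. For every $\pi_0$-admissible $\sigma:\pi\to G$, there is a torus $T$ commuting with $H_\sigma$ such that $\sigma(\pi')\subset H_\sigma T$.
\end{lemma}

\begin{proof}
We may fix $H_\sigma=H$. The group $HZ_G(H)^\circ$ has finite index in $N_G(H)$. So the monodromy group has a subgroup of bounded index of the form $H\Phi$, with $\Phi\subset Z_G(H)^\circ$ finite. By Jordan's theorem, $\Phi$ has an abelian subgroup of bounded index. That subgroup normalizes a maximal torus $T$ of $Z_G(H)^\circ$ by \cite[II.5.16]{SS}. So the index of $\sigma^{-1}(HT)$ in $\pi$ is bounded. Intersect all open subgroups of $\overline\pi$ whose index is at most this bound, and take the preimage in $\pi$.
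\end{proof}

\begin{notation}
Fix $H$ and a pinning of it.
\begin{itemize}
\item $\tH$ is the simply connected cover of $H$, and $Z$ is its center. We denote the map $\tH\to H$ by a bar.
\item $\Omega$ is the finite group of automorphisms of $\tH$ that preserve the pinning.
\item $G_H\subset N_G(H)$ is the stabilizer of the pinning. It maps to $\Omega$ with kernel $Z_G(H)$, so it is reductive.
\end{itemize}
\end{notation}

Multiplication gives a surjection
\begin{equation}\label{eq:isogeny}
\tH\rtimes G_H\to N_G(H),\qquad\text{with kernel }\{(z,\bar z^{-1})\mid z\in Z\}.
\end{equation}

\begin{lemma}\label{lem:lift}
There is an open normal subgroup $\pi_0$ such that every element of $E(R,H,\cX)$ comes from a $\pi_0$-admissible homomorphism $(u,c):\pi\to\tH\rtimes G_H$. The identity component of the monodromy group of $(u,c)$ is $\tH$. In particular, $c$ has finite image.
\end{lemma}

\begin{proof}
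We may assume that the set is nonempty. Then each $R_s$ is unipotent on an open subgroup of $I_s$, so all elements of the set are admissible for a single $\pi_0$. Represent them by homomorphisms $\sigma:\overline\pi\to N_G(H)$ with $H_\sigma=H$.

The obstruction to lifting $\sigma$ through \eqref{eq:isogeny} lies in $H^2(\overline\pi,Z)$. There are finitely many actions of $\overline\pi$ on $Z$, hence finitely many possible obstructions. They vanish on $\pi$, because $U$ is an affine curve. So they all vanish on $\pi/K'$, for some open subgroup $K'\subset K$ that is normal in $\pi$. Choose lifts that factor through $\pi/K'$.

On $I_s\cap\pi_0$, such a lift is the product of a unipotent homomorphism and a homomorphism to the kernel of \eqref{eq:isogeny}. The image of $I_s\cap\pi_0$ in $\pi/K'$ is topologically finitely generated, so there are finitely many possibilities for the second factor. Shrinking $\pi_0$ kills all of them.

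Finally, $\tH$ is the only connected subgroup of $\tH\rtimes G_H$ with image $H$.
\end{proof}

\subsection{The part with dense image}\label{ssec:ss}
Let $\theta:\pi\to\Omega$ be a continuous homomorphism, and let $\pi_1\subset\ker\theta$ be an open normal subgroup of $\pi$. A \emph{cocycle} is a continuous map $u:\pi\to\tH$ such that $(u,\theta):\pi\to\tH\rtimes\Omega$ is a homomorphism. We write $u\approx u'$ if these homomorphisms are conjugate under $\tH$.

\begin{notation}
$\mathcal C(\theta,\pi_1)$ is the set of periodic classes of cocycles $u$ such that $u(\pi_1)$ is Zariski dense in $\tH$ and all the groups $u(I_s\cap\pi_1)$ are unipotent.
\end{notation}

Let $\alpha_i$ and $\varpi_i$, for $i\in\Delta$, be the simple roots and the fundamental weights. Put
\[
\lambda_i=2\varpi_i-\alpha_i=\sum_{j\neq i}a_{ij}\varpi_j,\qquad a_{ij}\geq0.
\]
The group $\tH\rtimes\Omega$ acts on $\bigoplus_iV_{\varpi_i}$ and on $\bigoplus_iV_{\lambda_i}$, with $\Omega$ permuting chosen highest weight vectors. Let $U_\theta\to U$ be the finite \'etale cover given by the $\pi$-set $\Delta$. Through these two representations, a cocycle $u$ defines local systems $V(u)$ and $V'(u)$ on $U_\theta$.

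\begin{lemma}\label{lem:ss}
Let $u,u'\in\mathcal C(\theta,\pi_1)$.
\begin{enumerate}
\item If $V(u)\cong V(u')$, then $u\approx u'$.
\item The image of $(V,V'):\mathcal C(\theta,\pi_1)\to\cE(U_\theta\sqcup U_\theta)$ is definable.
\item If $V(u)$ and $V(u')$ lie in the same block, then $(u(\gamma),\theta_\gamma)$ and $(u'(\gamma),\theta_\gamma)$ are conjugate under $\tH$, for all $s$ and all $\gamma\in I_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with two observations. First, two homomorphisms $\pi_1\to\tH$ with dense images and equal fundamental characters are conjugate. Indeed, consider the closure of their joint image in $\tH\times\tH$. The kernel of either projection is a normal subgroup of $\tH$ that consists of unipotent elements, so it is trivial. Hence the closure is the graph of an automorphism. This automorphism fixes all characters, so it is inner.

Second, let $\mathbb T=\mathbb G_m^\Delta$ act on the spaces $V_{\varpi_i}$ by scalars. Inside $\prod\GL(V_{\varpi_i})$ we have $\mathbb T\cap\tH=Z$. The character groups of $\mathbb T$ and $\mathbb T/Z$ are the weight lattice and the root lattice. Each has a basis permuted by $\pi$. In particular $(\mathbb T/Z)^\pi$ is connected, so $\mathbb T^\pi$ maps onto it.

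(1) We may assume that $u=u'$ on $\pi_1$. By Schur's lemma, the isomorphism $V(u)\to V(u')$ is some $t\in\mathbb T$, and $u'(\gamma)=t\,\theta_\gamma(t)^{-1}u(\gamma)$. The image of $t$ in $\mathbb T/Z$ is therefore $\pi$-invariant. So $t\in Z\cdot\mathbb T^\pi$, and $u\approx u'$.

(2) Let $\pi^i$ be the stabilizer of $i\in\Delta$ in $\pi$. Consider the pairs $(v,v')\in\cE(U_\theta\sqcup U_\theta)$ that have the correct ranks and whose restrictions to $\pi_1$ have unipotent local monodromy. They form finitely many blocks. Write $v_i$ and $v'_i$ for the corresponding representations of $\pi^i$. We claim that the image is given by the following conditions:
\begin{enumerate}
\item[(a)] there is $u_1:\pi_1\to\tH$ with dense image such that $v_i|_{\pi_1}\cong V_{\varpi_i}\circ u_1$ for all $i$;
\item[(b)] $v'_i|_{\pi_1}\cong V_{\lambda_i}\circ u_1$ for all $i$;
\item[(c)] $v'_i$ occurs both in $v_i\otimes v_i$ and in $\bigotimes_{j\neq i}v_j^{\otimes a_{ij}}$, for all $i$.
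\end{enumerate}

The representation $V_{\lambda_i}$ occurs exactly once in each of $V_{\varpi_i}^{\otimes2}$ and $\bigotimes_jV_{\varpi_j}^{\otimes a_{ij}}$. If $x_j\in V_{\varpi_j}$ are the chosen vectors and $f_i$ is the lowering operator, the highest weight vectors of these copies are $x_i\otimes f_ix_i-f_ix_i\otimes x_i$ and $\bigotimes_jx_j^{\otimes a_{ij}}$. Both are fixed by the stabilizer of $i$ in $\Omega$. So the conditions are necessary.

Conversely, assume that they hold, and identify $v_i$ with $V_{\varpi_i}$ using (a). For $\gamma\in\pi$, the homomorphisms $\delta\mapsto u_1(\gamma\delta\gamma^{-1})$ and $\theta_\gamma\circ u_1$ have equal fundamental characters, so they are conjugate. By Schur's lemma, $\gamma$ acts on $\bigoplus v_i$ as $t_\gamma h_\gamma\theta_\gamma$, with $t_\gamma\in\mathbb T$ and $h_\gamma\in\tH$. The images of the $t_\gamma$ form a cocycle of $\pi/\pi_1$ with values in $\mathbb T/Z$.

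An element $\gamma\in\pi^i$ acts on the two copies of $V_{\lambda_i}$ as $\varpi_i(t_\gamma)^2h_\gamma\theta_\gamma$ and $\lambda_i(t_\gamma)h_\gamma\theta_\gamma$. By (b) and (c) the two copies are isomorphic, and they are irreducible on $\pi_1$. Hence $\alpha_i(t_\gamma)=1$. By Shapiro's lemma, the cocycle is a coboundary. After rescaling the identifications we have $t_\gamma\in Z$. Then $u(\gamma)=t_\gamma h_\gamma$ is a cocycle with $(V(u),V'(u))\cong(v,v')$. It is periodic by the argument for (1). This proves the claim.

It remains to express the conditions by tests. For (c) this is clear. Given (a), condition (b) says that $v'_i|_{\pi_1}$ minus a fixed polynomial in the $\rho_j:=v_j|_{\pi_1}$ has norm zero for the form $\dim\Hom$. That norm is a linear combination of tests.

For (a), consider the following infinite system of equations: each tensor product of the $\rho_i$ and their duals has as many invariants as the corresponding representation of $\tH$. These equations follow from (a). If they hold, the ring homomorphism $V_{\varpi_i}\mapsto\rho_i$ from the representation ring of $\tH$ to that of $\pi_1$ preserves dimensions and the form $\dim\Hom$. So it sends irreducible representations to irreducible ones. By \cite{KLV}, a homomorphism with this property, from the Grothendieck semiring of a connected reductive group to that of an abstract group, comes from a homomorphism of groups. This gives $u_1$. It is continuous because $\bigoplus V_{\varpi_i}$ is faithful. The closure of its image is reductive and has no invariants in any nontrivial irreducible representation of $\tH$, so it is $\tH$. Thus the system is equivalent to (a).

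Finitely many tests suffice. To see this, apply Lemma \ref{lem:jordan} to the homomorphisms $\rho:\pi_1\to\prod\GL(V_{\varpi_i})$, and let $\pi'\subset\pi_1$ be the resulting subgroup. Impose two necessary conditions: each $\rho_i|_{\pi'}$ is irreducible, and each $\rho_i^{\otimes\dim\rho_i}$ has a nonzero invariant. The first implies that $H_\rho$ acts irreducibly on each $V_{\varpi_i}$, so its centralizer is $\mathbb T$. The second bounds the order of the intersection of the monodromy group with $\mathbb T$. Hence the monodromy group has a bounded number of components, and it lies in one of finitely many conjugacy classes. Each equation of the system depends only on this class, so finitely many of them imply the rest.

(3) Let $x=(u(\gamma),\omega)$, where $\omega=\theta_\gamma$. Its semisimple part $x_0$ has finite order. Choose $\phi:\SL_2\to Z_{\tH}(x_0)$ that sends the standard unipotent element to the unipotent part of $x$. Fix $t\in\Ql^\times$ of infinite order and put $y=x_0\phi(\operatorname{diag}(t,t^{-1}))$. Define $x',x_0',\phi',y'$ from $u'$ in the same way.

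The $\tH$-invariant functions on $\tH\omega$ have as a basis the twisted characters of the $V_\lambda$ with $\omega\lambda=\lambda$. By induction on $\lambda$, they are generated by the twisted characters of $\bigotimes_{i\in O}V_{\varpi_i}$, where $O$ is an orbit of $\omega$. The value of such a character at $y$ is $\tr(y^{|O|}\mid V_{\varpi_i})$, for any $i\in O$. It is determined by the Jordan form of $x^{|O|}$ on $V_{\varpi_i}$, hence by the block of $V(u)$.

Semisimple elements have closed orbits, so after conjugating we have $y=y'$. Taking powers shows that $\phi$ and $\phi'$ agree on the diagonal torus, and then $x_0=x'_0$. Two $\mathfrak{sl}_2$-triples in the Lie algebra of $Z_{\tH}(x_0)$ with the same semisimple element are conjugate. So $x$ and $x'$ are conjugate.
\end{proof}

\subsection{The part with finite image}\label{ssec:torus}
Let $T$ be a torus over $\Ql$ on which $\pi$ acts through a finite quotient $\pi/\pi_1$ of order $m$. In cohomology groups we regard $T$ as a discrete module.

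\begin{notation}
$\cD(T,\pi_1)$ is the group of continuous $\pi$-equivariant homomorphisms $\pi_1\to T$ that have finite image and are trivial on all inertia groups. Let $Y\to U$ be the cover corresponding to $\pi_1$. A basis of characters of $T$ embeds $\cD(T,\pi_1)$ in $\cE(Y\sqcup\dots\sqcup Y)$.
\end{notation}

Corestriction gives a homomorphism $\cor:\cD(T,\pi_1)\to H^1(\pi,T)$. By the double coset formula,
\begin{equation}\label{eq:cor}
\cor(\chi)|_{\pi_1}=\chi^m,\qquad\cor(\chi)|_{I_s}=1.
\end{equation}
The group $\cD(T,\pi_1)$ is torsion and has finite $m$-torsion, so its $m$-th powers have finite index. Also, $H^1(\pi/\pi_1,T)$ is finite. Therefore the image of $\cor$ has finite index in the group of all classes whose restriction to $\pi_1$ lies in $\cD(T,\pi_1)$.

\begin{lemma}\label{lem:torus}
Let $(T,\pi_1)$ and $(T',\pi_1')$ be as above, and put $\mathbb S=T\times T'$. Let $\mathbb S\rtimes\pi$ act on a variety $\mathcal Y$ over $\Ql$, with an open subgroup of $\pi$ acting trivially. For $(\chi,\chi')\in\cD(T,\pi_1)\times\cD(T',\pi'_1)$, let $a$ be a cocycle that represents $(\cor\chi,\cor\chi')$. Then the set of $(\chi,\chi')$ for which the twisted action $y\mapsto a(\gamma)\gamma y$ of $\pi$ has a fixed point is definable.
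\end{lemma}

\begin{proof}
A pair $(\chi,\chi')$ is a tuple of unramified characters on curves $Y_1,\dots,Y_r$. Let $\mathcal A$ be the product of the Jacobians of the $\overline Y_j$. Then $(\chi,\chi')$ lies in the group $\widehat{\mathcal A}$ of characters of finite order of the fundamental group of $\mathcal A$. By class field theory, $\widehat{\mathcal A}$ is a block. For an abelian subvariety $\mathcal B\subset\mathcal A$, let $\mathcal B^\perp$ be the group of characters that are trivial on $\mathcal B$. It equals $\widehat{\mathcal A/\mathcal B}$, so it is divisible.

We first show that the cosets of $\mathcal B^\perp$ are definable. For large $d$, an Abel--Jacobi map $\prod_j\Sym^d\overline Y_j\to\mathcal A$ is smooth and projective with connected fibers. Take a general complete intersection curve in the preimage of $\mathcal B$. By the Lefschetz theorem, its fundamental group maps onto that of $\mathcal B$. Let $D$ be the dense open subset of this curve where the divisors are reduced and avoid the punctures. The universal divisor over $D$ defines a term, which sends an element of $\widehat{\mathcal A}$ to its pullback to $D$. Take $\tau$ to be the pullback of $\chi_0^{-1}$. The resulting test is the characteristic function of $\chi_0\mathcal B^\perp$.

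Next, let $\psi:\mathcal A'\to\mathcal A$ be a homomorphism of abelian varieties. The divisible group $\psi(\mathcal A')^\perp$ has finite index in $\ker\psi^*$. So it lies in every subgroup of finite index of $\ker\psi^*$, and all cosets of such subgroups are definable.

Choose an open normal subgroup $\pi_*\subset\pi_1\cap\pi'_1$ of $\pi$ that acts trivially on $\mathcal Y$. The torus $\mathbb S$ has finitely many stabilizers on $\mathcal Y$. If $y$ is fixed by the twisted action, its stabilizer $S$ is $\pi$-stable and contains $a(\pi_*)$. So it is enough to fix a $\pi$-stable $S$ and to treat the set of pairs for which $a(\pi_*)\subset S$ and there is a fixed point in $\mathcal Y^S$.

The equivariance of $\chi$ and $\chi'$, and the condition $a(\pi_*)\subset S$, are given by finitely many equations. By \eqref{eq:cor}, each of them says that a product of powers of conjugates of the coordinate characters is trivial on a finite cover. So these conditions define a subgroup $\ker\psi^*$, where $\mathcal A'$ is a product of Jacobians. On this subgroup, the class of $a$ modulo $S$ is a homomorphism to the finite group $H^1(\pi/\pi_*,\mathbb S/S)$. Its fibers are definable by the previous paragraph. The existence of a fixed point in $\mathcal Y^S$ depends only on this class.
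\end{proof}

Taking $T'=1$ and $\mathcal Y$ a point, we see that $\cD(T,\pi_1)$ itself is definable.

\subsection{Proof of the result for general groups (Theorem \ref{thm:main})}\label{ssec:main.pf}

\begin{definition}
A \emph{chart} $\kappa=(T,c_0,\pi_1)$ consists of a torus $T\subset G_H$, a continuous homomorphism $c_0:\pi\to N_{G_H}(T)$ with finite image, and an open normal subgroup $\pi_1$ with $c_0(\pi_1)\subset T$. The homomorphism $c_0$ gives an action of $\pi$ on $T$ and a homomorphism $\theta:\pi\to\Omega$. We put
\[
P_\kappa=\mathcal C(\theta,\pi_1)\times\cD(T,\pi_1).
\]
To $(u,\chi)\in P_\kappa$ we attach the $G$-local system
\[
\sigma_\kappa(u,\chi):\gamma\mapsto\bar u(\gamma)\,a(\gamma)\,c_0(\gamma),
\]
where $a$ is a cocycle that represents $\cor\chi$.
\end{definition}

Since $T$ commutes with $H$, this is a homomorphism, and its conjugacy class does not depend on the choices. It is periodic, and the identity component of its monodromy group is $H$. By Lemmas \ref{lem:ss} and \ref{lem:torus}, the map $(u,\chi)\mapsto(\Ql,V(u),V'(u),\chi)$ identifies $P_\kappa$ with a definable subset of $\cE(C_\kappa)$, where
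\[
C_\kappa=U\sqcup U_\theta\sqcup U_\theta\sqcup Y\sqcup\dots\sqcup Y.
\]
The constant sheaf on $U$ is included so that these local systems are never zero.

\begin{lemma}\label{lem:cover}
The set $E(R,H,\cX)$ is covered by the images of finitely many charts. Its preimage in any $P_\kappa$ is definable.
\end{lemma}

\begin{proof}
Lift the elements of $E(R,H,\cX)$ to pairs $(u,c)$ as in Lemma \ref{lem:lift}. Each $u$ is periodic. Indeed, a power of $F$ preserves $\pi_0$, $\theta$ and the given $G$-local system. Its iterates can change the class of $u$ only by an element of $\Omega$ and a cocycle $\overline\pi\to Z$, and there are finitely many of these.

By Lemma \ref{lem:jordan}, there is a fixed $\pi'$ such that each $c(\pi')$ lies in a maximal torus of $G_H$. Let $J$ be the identity component of the centralizer of $c(\pi')$ in $G_H$. It contains that maximal torus, so it lies in one of finitely many conjugacy classes, and $c(\pi')\subset Z(J)$. The torus $T=Z(J)^\circ$ is normalized by $c(\pi)$, and the image of
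\[
\bar c:\overline\pi\to N_{G_H}(T)/T
\]
has bounded order. After conjugating by $G_H$, we may therefore assume that $(T,\bar c)$ belongs to a fixed finite list.

Fix such a pair and put $\pi_1=\pi_0\cap\ker\bar c$. Two of our homomorphisms $c$ that lie over $\bar c$ differ by a cocycle with values in $T$, whose restriction to $\pi_1$ lies in $\cD(T,\pi_1)$. We saw that the image of $\cor$ has finite index among such classes. So finitely many choices of $c_0$ suffice. This proves the first assertion.

By \eqref{eq:cor}, the restriction of $\sigma_\kappa(u,\chi)$ to $I_s$ is conjugate to that of $\bar uc_0$. By Lemma \ref{lem:ss}(3), whether it has type $R$ depends only on the block of $V(u)$. The fixed points of $\sigma_\kappa(u,\chi)$ on $\cX$ are the fixed points of $ac_0$ on $\cX^H$. So their absence is a definable condition, by Lemma \ref{lem:torus}.
\end{proof}

\begin{lemma}\label{lem:overlap}
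For any two charts $\kappa,\kappa'$, the relation $\sigma_\kappa(u,\chi)=\sigma_{\kappa'}(u',\chi')$ is a definable subset of $P_\kappa\times P_{\kappa'}$. Its fibers over $P_\kappa$ have bounded size.
\end{lemma}

\begin{proof}
Put $c=ac_0$ and $c'=a'c'_0$. All the homomorphisms $(u,c)$ and $(u',c')$ are admissible for $\pi_0=\pi_1\cap\pi_1'\cap\ker c_0\cap\ker c'_0$. So they factor through the corresponding $\overline\pi$.

An element of $G$ that conjugates $\bar uc$ to $\bar u'c'$ normalizes $H$. By \eqref{eq:isogeny}, the relation therefore holds if and only if there are $\omega\in\Omega$ with $\omega\theta\omega^{-1}=\theta'$, and a cocycle $z:\overline\pi\to Z$ for the action $\theta'$, such that
\begin{enumerate}
\item[(i)] $\omega(u)\approx zu'$;
\item[(ii)] $gcg^{-1}=\bar z^{-1}c'$ for some $g\in G_H$ that maps to $\omega$.
\end{enumerate}
There are finitely many pairs $(\omega,z)$. Fix one.

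Identify $U_\theta$ with $U_{\theta'}$ by $\omega$. By Lemma \ref{lem:ss}(1), condition (i) says that $V(u)$ is isomorphic to the twist of $V(u')$ by the rank one local system defined by $z$. This is expressed by one test on each component.

Condition (ii) is definable by Lemma \ref{lem:torus}. There we take $\mathcal Y$ to be the fiber of $G_H\to\Omega$ over $\omega$, with the actions
\[
(t,t')\cdot g=t'gt^{-1},\qquad\gamma\cdot g=\bar z(\gamma)^{-1}c'_0(\gamma)\,g\,c_0(\gamma)^{-1}.
\]

Finally, fix $(u,\chi)$. Condition (i) determines the class of $u'$. Let $\pi_*$ be an open normal subgroup of $\pi$ inside $\pi_0$ on which $z$ is trivial. By (ii) and \eqref{eq:cor}, the restrictions of $\chi^m$ and $\chi'^{m'}$ to $\pi_*$ are conjugate, where $m$ and $m'$ are the indices of $\pi_1$ and $\pi_1'$. So the same characters of $\pi_*$ occur in a faithful representation of $G$ under both. This leaves boundedly many possibilities for $\chi'^{m'}|_{\pi_*}$, and the homomorphism $\chi'\mapsto\chi'^{m'}|_{\pi_*}$ has finite kernel.
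\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Frobenius acts on charts by $F\kappa=(T,c_0\circ F^{-1},F(\pi_1))$, and all its orbits are finite. By Lemma \ref{lem:cover}, there is a finite $F$-stable set of charts whose images cover $E(R,H,\cX)$.

Let $C$ be the disjoint union of the corresponding curves $C_\kappa$. The automorphism $F$ carries the finite $\pi$-set that defines $C_\kappa$ to the one that defines $C_{F\kappa}$. So $C$ is given by a finite $\pi\rtimes\langle F\rangle$-set, and hence is defined over $\bF_q$.

Extension by zero embeds $\bigsqcup_\kappa P_\kappa$ in $\cE(C)$. Both this embedding and the map $\bigsqcup_\kappa\sigma_\kappa$ commute with $F$. Let $P\subset\cE(C)$ be the preimage of $E(R,H,\cX)$. It is definable by Lemma \ref{lem:cover}. By Lemma \ref{lem:overlap}, the fibers of the surjection $P\to E(R,H,\cX)$ have bounded size and form a definable equivalence relation. The result now follows from Theorem \ref{thm:GL}.
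\end{proof}

\appendix
\section{Local systems and automorphic forms on $\GL_n$}\label{app:aut}

Here we prove Theorem \ref{thm:aut}. In \S\S\ref{ssec:known} we list the results that we quote, and in \S\S\ref{ssec:aut.pf} we combine them.

\subsection{Results from the literature}\label{ssec:known}
Let $X$ be a connected component of $\overline C_w$, with function field $k$, ad\`eles $\mathbb A$ and genus $g$. Let $K_1(\fn)$ be the group of integral ad\`elic matrices in $\GL_n$ whose last row is $(0,\dots,0,1)$ modulo $\fn$. The set $\Bun_w$ is the product, over all components, of the sets $\GL_n(k)\backslash\GL_n(\mathbb A)/K_1(\fn)$. Let $\mathcal L$ be the $L^2$-space of one such set.

\begin{enumerate}
\item\label{it:laf} Unitary cuspidal representations of $\GL_m(\mathbb A)$ correspond bijectively to irreducible Weil local systems of rank $m$ and weight $0$ on open subsets of $X$. The bijection matches Satake parameters with Frobenius eigenvalues. It preserves local $\varepsilon$-factors, hence conductors. Every irreducible Weil local system is a twist of one of weight $0$. See \cite[VI.9, VII.6]{Laf}. Cuspidal representations occur with multiplicity one and have generic local components \cite{Sh}.
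\item\label{it:new} A generic irreducible representation of $\GL_m(k_v)$ of conductor $c$ has a nonzero $K_1(\mathfrak p_v^j)$-fixed vector if and only if $j\geq c$. For $j=c$ this vector is unique up to a scalar \cite{JPSS,Ja}.
\item\label{it:spec} The space $L^2(\GL_n(k)\backslash\GL_n(\mathbb A))$ is a direct integral of representations unitarily induced from the discrete spectra of Levi subgroups \cite{MW2}. A representation in the discrete spectrum of a general linear group is a quotient of $\rho|\cdot|^{(j-1)/2}\times\dots\times\rho|\cdot|^{(1-j)/2}$, with $\rho$ unitary cuspidal \cite{MW1}.
\end{enumerate}

\subsection{Proof of Theorem \ref{thm:aut}}\label{ssec:aut.pf}

\begin{lemma}\label{lem:cond}
If a representation in item \ref{it:spec} has a nonzero $K_1(\fn)$-fixed vector, then each cuspidal $\rho$ from which it is built has conductor at most $\fn$.
\end{lemma}

\begin{proof}
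Fix a place $v$, and let $c$ be its multiplicity in $\fn$. Some representation $\rho_1\times\dots\times\rho_r$, induced from unramified twists of the local components in question, contains a nonzero $K_1(\mathfrak p_v^c)$-invariant function $f$. Choose $x\in\GL_n(\mathcal O_v)$ with $f(x)\neq0$.

The group $xK_1(\mathfrak p_v^c)x^{-1}$ is the stabilizer in $\GL_n(\mathcal O_v)$ of a row vector $(\eta_1,\dots,\eta_r)$ modulo $\mathfrak p_v^c$. Each $\eta_i$ is a multiple of a primitive vector. So the intersection of this group with the $i$-th Levi factor contains a conjugate of the group $K_1(\mathfrak p_v^c)$ of that factor. This conjugate fixes $f(x)$, and item \ref{it:new} applies.
\end{proof}

The next lemma is a form of Harder's theorem \cite{Ha}. We need a bound that does not depend on the constant field.

\begin{lemma}\label{lem:support}
A cusp form of level $K_1(\fn)$ vanishes at every bundle for which two consecutive Harder--Narasimhan slopes differ by more than $2g+\deg\fn$.
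\end{lemma}

\begin{proof}
Let $\mathcal V'\subset\mathcal V$ be the corresponding step of the filtration. By Serre duality, we have $H^1(X,\mathcal Hom(\mathcal V/\mathcal V',\mathcal V')(-\fn))=0$. Let $x\in\GL_n(\mathbb A)$ represent $\mathcal V$ with its level structure, and let $N$ be the unipotent radical of the parabolic subgroup defined by $\mathcal V'$. The vanishing of $H^1$ gives
\[
N(\mathbb A)=N(k)\cdot\big(N(\mathbb A)\cap xK_1(\fn)x^{-1}\big).
\]
So the value of the form at $x$ equals its constant term along $N$, which is zero.
\end{proof}

Let $\cU$ consist of the bundles that have degree $0$ and maximal slope at most $n(2g+\deg\fn)$ on each component of $\overline C$. It is open, of finite type and $W$-stable. By Lemma \ref{lem:support}, it contains the degree $0$ part of the support of every cusp form.

By items \ref{it:laf} and \ref{it:spec} and Lemma \ref{lem:cond}, the space $\mathcal L$ is a direct integral of characters of the Hecke algebra. Each of them comes from a Weil local system with the three properties in Notation \ref{not:aut}.

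Let $\xi$ be an irreducible geometric local system of rank $n$ and conductor $\fn$ that is fixed by the Frobenius of $X$. Its Weil structures of weight $0$ are the unitary twists of any one of them. They correspond to cuspidal representations $\rho\otimes z^{\deg}$ with $|z|=1$. Let $\mathcal L_\xi\subset\mathcal L$ be the part of the spectrum that comes from these representations. The orthogonal complement of $\mathcal L_\xi$ is a direct integral of characters that do not come from Weil structures on $\xi$.

By item \ref{it:new}, $\rho$ has a unique $K_1(\fn)$-fixed vector $\phi$, up to a scalar. So $\mathcal L_\xi$ is the closed span of the functions $\phi\cdot1_{\deg=e}$, for $e\in\Z$. None of these functions is zero. Indeed, $\xi$ is irreducible, so the representations $\rho\otimes z^{\deg}$ with $z^n=1$ are pairwise non-isomorphic. Hence the $n$ functions $\phi\cdot z^{\deg}$ are linearly independent, and $\phi$ is nonzero on each residue class of degrees modulo $n$. Translation by a central id\`ele of degree $1$ shifts the degree by $n$ and multiplies $\phi$ by a scalar, so $\phi$ is nonzero in every degree.

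Thus $\mathcal L_\xi$ is graded by the degree, and its part of degree $0$ is a line of functions supported on $\cU$.

An element of $A^w$ gives such a $\xi$ for each component of $\overline C_w$, and hence a subspace $\bigotimes\mathcal L_\xi$ of $L^2(\Bun_w)$. These subspaces are mutually orthogonal. Let $\Pi_w$ be the projection onto their sum. Each of them contributes $1$ to $\Tr_\cU(\Pi_w)$, so $|A^w|=\Tr_\cU(\Pi_w)<\infty$. In the direct integral decomposition, $h\in\mathscr H_w$ acts as multiplication by $\widehat h$, and $\Pi_w$ acts as multiplication by $1_{\widetilde A}$. This gives the bound on $\|h-\Pi_w\|$. \qed

\end{document}
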